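\documentclass[11pt,a4paper,twoside]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{Def}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\gl}[2]{\mathrm{GL}(#1,#2)}
\newcommand{\pf}{\noindent{\bf Proof~}}
\newcommand{\eop}{\hfill $\Box$\par\bigskip}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\vspace*{-2cm}\bf Unipotent automorphisms of vector spaces over division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An automorphism $x$ of a group $G$ is called \emph{$n$-unipotent} if $[g,_n x]=1$ for all $g\in G$. When $G$ is the additive group of a vector space, this means that $(x-1)^n=0$. The model for the whole subject is Kolchin's theorem \cite{kolchin}: a group of unipotent matrices over a field is conjugate to a group of unitriangular matrices, and so it is nilpotent. Casolo and Puglisi \cite{cp} asked how far this theorem reaches. They proved nilpotency when $G$ has the maximal condition, and also for finitely generated groups of $n$-unipotent automorphisms of finitely generated profinite groups. The case that looks closest to the classical one has, however, remained open.

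\bigskip

{\bf Question 1} \emph{Let $D$ be a division ring and $H$ a subgroup of $\gl nD$ consisting of unipotent matrices. Is $H$ nilpotent?}

\bigskip

This is known as Kolchin's problem. It is equivalent to asking whether $H$ can be put in unitriangular form (see section 1.3 of \cite{sw}). The answer is positive in characteristic $0$ and in characteristic $p>(n-1)(n-\lfloor n/2\rfloor)$, by a theorem of Mochizuki \cite{mochizuki}. It is also positive in characteristic $2$ (see Derakhshan and Wagner \cite{dw}). We shall prove that it is negative in every odd characteristic.

In characteristic $p$ a unipotent subgroup of $\gl nD$ has finite exponent, and it is nilpotent as soon as it is locally finite. A counterexample must therefore contain an infinite finitely generated group of finite exponent. We use the free Burnside group $B(m,n)$ of rank $m\geq2$ and large odd exponent $n$, which is infinite by the theorem of Novikov and Adian \cite{na}. It is a limit of hyperbolic groups, and the first step is to show that these groups act on cube complexes.

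\bigskip

{\bf Theorem A} \emph{There is an integer $n_0$ such that, for every $m\geq 2$ and every odd $n\geq n_0$, the group $B(m,n)$ is the direct limit of a sequence of epimorphisms $G_0\to G_1\to\cdots$ with the following properties. Each $G_i$ is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex, and its finite subgroups have order dividing $n$.}

\bigskip

Osajda \cite{osajda} constructed actions with unbounded orbits on cube complexes for Burnside groups of composite exponent. Here we need proper cocompact actions of the approximating groups. As in Wise's work on small cancellation groups \cite{wise}, we extend walls across each new relator. The difficulty is that the exponent is fixed, so that a wall must never follow a later relator for more than a bounded number of periods. We let a wall cross each relator in one of two ways. The choices are read off a random solution of a system of linear equations over $\mathbb F_2$, and the equations forbid periodic behaviour.

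Theorem A, together with theorems of Agol \cite{agol} and Moody \cite{moody}, leads to an embedding of the whole group algebra.

\bigskip

{\bf Theorem B} \emph{Let $K$ be any field, let $m\geq 2$, and let $n\geq n_0$ be odd. There is a division $K$-algebra $D$ such that the group algebra $K[B(m,n)]$ embeds in the matrix ring $M_n(D)$.}

\bigskip

The passage from cube complexes to division rings follows the method of Linnell and Schick \cite{ls} and Schreve \cite{schreve}, which Fisher and S\'anchez-Peralta \cite{fsp} applied to torsion-free groups over arbitrary fields. Hyperbolicity alone would not suffice: Mghirbi and Douglas \cite{md} have found torsion-free hyperbolic groups whose group algebras in characteristic $p$ embed in no division ring.

Taking for $n$ a power of the characteristic, we obtain the answer to Question 1.

\bigskip

{\bf Theorem C} \emph{Let $p$ be an odd prime and $n\geq n_0$ a power of $p$. There is a division ring $D$ of characteristic $p$ such that $\gl nD$ contains a two-generator unipotent subgroup which is not nilpotent, namely a copy of $B(2,n)$. Kolchin's theorem holds for all division rings of a given characteristic if and only if that characteristic is $0$ or $2$.}

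\bigskip

For large primes $p$ there are thus counterexamples in every degree $n\geq p$, while Mochizuki's theorem excludes the degrees below about $\sqrt{2p}$. We do not decide the degrees in between.

\section{Vector spaces over division rings}

We begin with the combinatorial device that will keep walls from being periodic. A word is \emph{primitive} if it is not a proper power. The first lemma is a simple relative of a theorem of Mignosi, Restivo and Salemi \cite{mrs}.

\begin{lemma}\label{cube} A periodic bi-infinite word of least period $l$ has a position at which no cube $u^3$ with $0<|u|<l$ begins.
\end{lemma}

\pf Otherwise, for each position $i$, let $q(i)<l$ be the least length of a word whose cube begins at $i$. Choose $i$ with $q=q(i)$ maximal, and let $u^3$ be the corresponding cube. Then $u$ is primitive. Suppose that $q'=q(i+q)<q$. At the position $i+q$ we read both $u^2$ and a cube $u'^3$ with $|u'|=q'$. By the theorem of Fine and Wilf, their common part has length less than $q+q'<2q$. So $u'^3$ is a prefix of $u^2$ and also begins at $i$, a contradiction. Hence $q(i+q)=q$. Repeating the argument shows that the word has period $q<l$, which is absurd.\eop

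Let a group $\Lambda$ act on a countable tree $\UU$, in such a way that only the identity fixes pointwise a path with two edges. Paths in trees are always reduced. The \emph{type} of an oriented path with three edges is its $\Lambda$-orbit. The \emph{word} of a path $e_0,e_1,\dots,e_{k+1}$ is the sequence of the $k$ types of $(e_{i-1},e_i,e_{i+1})$. By the hypothesis on stabilizers, a path is determined by its word and its first two edges. A \emph{colouring} of a tree is a map from its unoriented edges to $\mathbb F_2=\{0,1\}$.

\begin{lemma}\label{colour} There is a $\Lambda$-invariant set $\Omega$ of colourings of $\UU$, carrying a $\Lambda$-invariant probability measure, with the following property. If $c\in\Omega$ and a path has word $u^{12}$ with $u$ primitive, then the sequence of colours along the path does not have period $|u|$.
\end{lemma}

\pf Consider the periodic bi-infinite words in the types, up to shift and up to the reversal induced by reversing paths. In each of them, of least period $l$, choose one factor $w$ with $10l\leq |w|<11l$ which neither begins nor ends with the cube of a word of length less than $l$. This is possible by lemma \ref{cube}, applied in both directions. For every unoriented path $P=(e_0,\dots,e_k)$ whose word, in one of the two directions, is a chosen factor, put
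$$f_P=e_0+e_l+e_{k-l}+e_k$$
in the $\mathbb F_2$-space having the edges as a basis.

We claim that the $f_P$ are linearly independent. Suppose that the $f_P$ of a non-empty finite set of paths have sum zero. Fix a root in $\UU$, and among the edges of these paths let $e$ be one farthest from the root. Then $e$ is an extreme edge of each of our paths that contains it. Since it cancels, there are two such paths $P\ne P'$, with periods $l\leq l'$. Starting from $e$, each of them travels towards the root for at least half of its length. So they share their first $5l+1$ edges, and their words share the first $5l-1\geq 3l$ letters. The word of $P'$ then begins with the cube of a word of length $l$, whence $l=l'$. The two words now come from the same periodic word, so they have the same length and are equal. Therefore $P=P'$, and the claim is proved.

It follows that the set $\Omega$ of colourings whose linear extensions take the value $1$ on every $f_P$ is not empty. It is a coset of a compact group, and $\Lambda$ acts on it by affine maps. Hence $\Lambda$ preserves its Haar measure. A path with word $u^{12}$ contains one of the paths $P$, with $l=|u|$. If its colours had period $l$, the value on $f_P$ would be $0$.\eop

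The next lemma, due to Bowen \cite{bowen}, turns random colourings into periodic ones.

\begin{lemma}\label{periodic} Let $\Gamma$ be a free group of finite rank, $P$ a ball about $1$ in $\Gamma$, and $\Sigma$ a finite set. Let $\nu$ be a shift-invariant probability measure on $\Sigma^\Gamma$. There is $\chi\in\Sigma^\Gamma$, with stabilizer of finite index, such that for every $\gamma\in\Gamma$ the pattern $w\mapsto\chi(\gamma w)$ on $P$ has positive probability.
\end{lemma}

\pf Let $x(\alpha)$ be the probability of the pattern $\alpha$. For a free generator $s$, let $x_s(\alpha,\alpha')$ be the probability that the patterns at $1$ and at $s$ are $\alpha$ and $\alpha'$. Then
$$\sum_{\alpha'}x_s(\alpha,\alpha')=x(\alpha)=\sum_{\alpha'}x_s(\alpha',\alpha).$$
This finite linear system also has a solution in non-negative integers with the same support. Using that solution, take a finite set with $x(\alpha)$ points labelled $\alpha$. Let each $s$ act on the right as a permutation sending $x_s(\alpha,\alpha')$ points labelled $\alpha$ to points labelled $\alpha'$. The labels satisfy $\alpha_{\omega s}(w)=\alpha_\omega(sw)$ whenever $w,sw\in P$, and hence $\alpha_{\omega w}(1)=\alpha_\omega(w)$ for $w\in P$. Now fix $\omega$ and put $\chi(\gamma)=\alpha_{\omega\gamma}(1)$.\eop

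We turn to geometry. Let $G$ act properly and cocompactly on a proper geodesic $\delta$-hyperbolic space $X$. For $g\in G$ of infinite order put $\|g\|=\lim d(x,g^ix)/i$. The \emph{axis} $A$ of $g$ is the union of the geodesics joining its two fixed points at infinity. We parametrize one of these geodesics by arc length, in the direction of $g$, and let $t_A(x)$ be the parameter of a point nearest to $x$. For $Y\subseteq X$, let $d_A(Y)$ be the diameter of the nearest point projection of $Y$ to $A$. We write $d_A(Y,Y')=d_A(Y\cup Y')$.

The constants implied by $O(\cdot)$ are always absolute. The following standard facts (see \cite{cdp}) will be used freely.
\begin{itemize}
\item[(H1)] $d_A(x,y)=|t_A(x)-t_A(y)|+O(\delta)\leq d(x,y)+O(\delta)$, and $t_A(g^ix)=t_A(x)+i\|g\|+O(\delta)$.
\item[(H2)] Along a geodesic $[x,y]$ the function $t_A$ is monotone up to $O(\delta)$. Unless $d_A(x,y)=O(\delta)$, a subsegment of $[x,y]$ runs within $O(\delta)$ of $A$, from the projection of $x$ to that of $y$. Conversely, if a subsegment of length $s$ has its ends within $s'$ of $A$, then $d_A(x,y)\geq s-2s'-O(\delta)$.
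\item[(H3)] For two axes, $\min\{d_A(x,A'),d_{A'}(x,A)\}\leq d_A(A')+d_{A'}(A)+O(\delta)$. This is Behrstock's inequality (see \cite{bbf}).
\item[(H4)] If $\|g\|$ exceeds a suitable multiple of $\delta$, then $d(x,gx)=\|g\|+2d(x,A)+O(\delta)$.
\end{itemize}

From the theory of Burnside groups we need the construction of Delzant and Gromov \cite{dg}, in the form given by Coulon. At each step the space is rescaled by a factor $\lambda$, cones of radius $\rho$ are attached along the axes of the short primitive elements, and the $n$-th powers of these elements are killed. Distances in a cone are governed by the function $\mu$ defined by
$$\sinh(\mu(t)/2)=\sinh\rho\,\sin\bigl(\tfrac12\min\{\pi,t/\sinh\rho\}\bigr).$$
It is non-decreasing and subadditive, and $\mu(t)\leq\min\{t,2\rho\}$. Moreover $t\leq 4\sinh(\mu(t)/2)$ whenever $\mu(t)<2\rho$.

\begin{thm}\label{DG} There is $\delta\geq1$ such that, for every sufficiently large $\rho$, there are $\beta\geq1$ and arbitrarily small $\lambda>0$ with the following property. For some $\tau>0$, all $m\geq2$, and all odd $n$ large enough in terms of $\rho$ and $\lambda$, the group $B(m,n)$ is the direct limit of a sequence of epimorphisms $G_0\to G_1\to\cdots$.

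Each $G_i$ acts properly and cocompactly on a proper geodesic $\delta$-hyperbolic space $X_i$. The group $G_0$ is free and $X_0$ is a rescaled Cayley tree. Each $G_i$ is non-elementary, its virtually cyclic subgroups are cyclic, and its finite subgroups have order dividing $n$. If $(G,X)$ and $(\ov G,\ov X)$ are consecutive terms and $\ov G=G/N$, then the following hold.
\begin{enumerate}
\item[(a)] There is a union $\LL$ of finitely many $G$-orbits of axes. The stabilizer of $L\in\LL$ is a cyclic group $\langle h_L\rangle$, and $N$ is generated by the elements $h_L^n$. Moreover $\tau\leq\|h_L\|\leq\beta$, and $d_L(L')\leq\beta$ for distinct $L,L'\in\LL$.
\item[(b)] There is an equivariant map $\zeta:X\to\ov X$, with $\rho$-dense image, whose fibres are the $N$-orbits. Each $L\in\LL$ has a path-connected cylinder, at Hausdorff distance $O(\delta)$ from $L$. The distance $d(\zeta x,\zeta y)$ is the infimum of the costs of the finite chains of points of $X$ leading from $x$ to $Ny$. A step from $z$ to $z'$ may be taken at cost $\lambda d(z,z')$. If $z$ and $z'$ lie in one cylinder, at distance $t$ in its length metric, it may also be taken at cost $\mu(\lambda t)$.
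\item[(c)] If $x\in X$ and $1\neq u\in N$, then $d_L(x,ux)\geq\frac9{10}n\|h_L\|$ for some $L\in\LL$.
\end{enumerate}
\end{thm}

The construction, including (a) and (b), is carried out in sections 4--7 of \cite{coulon}; see also the induction step in \cite{cs}. The factor $\lambda$ is fixed there by a lower bound for the exponent, and $n$ may then be any larger odd integer. Part (c) is Greendlinger's lemma \cite{coulon2}, which applies because $n\tau$ is large compared with $\delta$ and $\beta$.

We fix the constants in the following order. The local-to-global principle \cite{cdp} gives $M=M(\delta)$ such that, for large $\rho$, every $\rho$-local $(9,4)$-quasi-geodesic in a $\delta$-hyperbolic space is an $(M,M)$-quasi-geodesic, at Hausdorff distance at most $M$ from any geodesic with the same ends. Choose such a $\rho$, at least a large multiple of $M+\delta$. Let $a$ be a large multiple of $\sinh\rho$, and put $b=20\beta+a$. Let $J$ be a multiple of $b$ so large that all the terms $O(b)$ occurring below are less than $J/100$. Finally choose
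$$\lambda\leq\frac1{10J},\qquad R=\frac{4\sinh\rho}{\lambda},\qquad n_0\geq\frac{10R}{\tau},$$
with $n_0$ large enough for theorem \ref{DG}. From now on $n\geq n_0$ is odd.

Members of $\LL$ will be called \emph{lines}. We choose their generators so that $h_{gL}=gh_Lg^{-1}$. A geodesic $\alpha$ of $X$ is \emph{thin} if $d_L(\alpha)\leq1/\lambda$ for every line $L$.

\begin{lemma}\label{metric} The map $\zeta$ is $\lambda$-Lipschitz, and the following hold.
\begin{enumerate}
\item If $d(\zeta x,\zeta y)<2\rho$, then $d(x,uy)\leq R$ for some $u\in N$.
\item If $d(\zeta x,\zeta y)<3\rho$, then some path from $x$ to $Ny$ has its image within $5\rho$ of $\zeta x$.
\item If $\alpha$ is thin, then $\zeta\alpha$, parametrized by $\lambda$ times the arc length of $\alpha$, is a $\rho$-local $(9,4)$-quasi-geodesic.
\end{enumerate}
\end{lemma}

\pf The Lipschitz property is clear from (b). By the properties of $\mu$, the ends of a chain of cost $c<2\rho$ are at distance at most $4\sinh(c/2)/\lambda$. This gives 1. For 2, replace each step of a chain by a geodesic or by a path in the relevant cylinder, and note that the image of a cylinder has diameter at most $2\rho$.

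For 3, take $x,y\in\alpha$ with $\lambda d(x,y)\leq\rho$, and a chain of cost $c<2\rho$ from $x$ to $uy$. Then $d(y,uy)\leq2R$, so $u=1$ by (c). Cut the chain greedily into at most $2c+1$ pieces, each of which is a single step or has cost at most $1$. Now project to $\alpha$, and multiply distances by $\lambda$. A piece of cost at most $1$ moves the projection by at most $4$. So does a step in a cylinder, because $\alpha$ is thin. Any other step moves it by at most its cost plus $1$. Hence $\lambda d(x,y)\leq c+4(2c+1)=9c+4$.\eop

\begin{Def} A \emph{wall} of $(G,X)$ is a triple $W=(H,Y,\eps)$ where
\begin{enumerate}
\item $H$ is a finitely generated free subgroup of $G$, possibly trivial;
\item $Y$ is a non-empty closed $a$-quasiconvex subset of $X$, the \emph{carrier}, on which $H$ acts cocompactly;
\item $\eps:X\times X\to\mathbb F_2$ is $H$-invariant, satisfies $\eps(x,z)=\eps(x,y)+\eps(y,z)$, and vanishes on any two points joined by a path avoiding $Y$.
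\end{enumerate}
The wall \emph{separates} $x$ and $y$ if $\eps(x,y)=1$. It is \emph{$r$-aperiodic} if $d_A(Y)\leq20\|g\|+a$ whenever $A$ is the axis of an element $g$ of infinite order with $\|g\|\leq r$.
\end{Def}

A \emph{wall system} consists of the translates of finitely many walls, the translates of $W$ being indexed by $G/H$. The number of carriers meeting a ball is then bounded in terms of its radius. The system is \emph{proper} if the number of walls separating $x$ and $y$ tends to infinity with $d(x,y)$.

\begin{prop}\label{walls} For every $i$ and every $r$, the pair $(G_i,X_i)$ has a proper system of $r$-aperiodic walls.
\end{prop}

The proof is by induction on $i$, and takes the next five lemmas. For $i=0$ the midpoints of the edges of the tree will do. Consider a step from $(G,X)$ to $(\ov G,\ov X)$, and fix $r\geq2$. Let $r'\geq\beta$ be a large number, depending only on $r$ and the constants above, to be specified in lemma \ref{aperiodic}. By induction $(G,X)$ has a proper system of $r'$-aperiodic walls.

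Let $W=(H,Y,\eps)$ be one of them. For every line $L$ we have $d_L(Y)\leq b$. Hence $\eps(x,y)$ takes a single value on the pairs for which $t_L(x)$ and $t_L(y)$ lie on opposite sides of $t_L(Y)$, at distance at least $b$ from it. Indeed such points can be joined to the two ends of $L$ by paths avoiding $Y$. If this value is $1$, we say that $W$ \emph{crosses} $L$. In that case $Y$ meets $L$.

Let $S$ be the set of lines crossed by $W$. The group $H$ has finitely many orbits on $S$, because $\LL$ is locally finite. It acts freely on $S$, because each $d_L(Y)$ is finite. Let $\Phi$ be the free product of groups $\langle s_L\rangle$ of order two, for $L\in S$. Let $\TT$ be the tree with vertex set $\Phi$ and edges $\{v,vs_L\}$. The group $\Phi\rtimes H$ acts on $\TT$, and it is the free product of $H$ and finitely many groups of order two. Its subgroup $\Gamma$ preserving the parity of vertices is therefore free of finite rank. It acts freely on the edges, with finitely many orbits.

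Given a colouring $\chi$ of $\TT$, define elements $g_v\in G$ by $g_1=1$ and
$$g_{vs_L}=g_v\,h_L^{\pm j(L,c)},\qquad j(L,c)=\bigl\lceil (1+c)J/\|h_L\|\bigr\rceil .$$
Here $c\in\{0,1\}$ is the colour of the edge $\{v,vs_L\}$, and the sign is $+$ or $-$ according as $v$ is even or odd. We call $g_vL=g_{vs_L}L$ the line of this edge, and we put
$$W_v=g_vW,\qquad Y_v=g_vY,\qquad Z=\bigcup_vY_v .$$
Thus, whenever $W_v$ crosses a line, it is paired with a copy of itself, moved along that line by about $J$ or $2J$.

\begin{lemma}\label{shape} Let $v_0,\dots,v_k$ be a path in $\TT$, with lines $L_1,\dots,L_k$ and colours $c_1,\dots,c_k$. Let $x\in Y_{v_0}$ and $y\in Y_{v_k}$.
\begin{enumerate}
\item Any geodesic $[x,y]$ is a concatenation $\eta_0\sigma_1\eta_1\cdots\sigma_k\eta_k$, where $\eta_i$ lies within $O(b)$ of $Y_{v_i}$ and $\sigma_i$ lies within $O(\delta)$ of $L_i$. The length of $\sigma_i$ and the number $d_{L_i}(x,y)$ both equal $(1+c_i)J+O(b)$. So does $d_{L_i}(L_{i-1},L_{i+1})$, for $1<i<k$.
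\item The $L_i$ are distinct, and $d_L(x,y)=O(b)$ for every other line $L$.
\item The $Y_v$ are disjoint and form a locally finite family. The set $Z$ is $3J$-quasiconvex. Every line $L$ satisfies $d_L(Z)\leq3J$, and is crossed by either none or two of the $W_v$.
\end{enumerate}
\end{lemma}

\pf Consecutive lines are distinct, and $L_i$ and $L_{i+1}$ both meet $Y_{v_i}$. Let $\kappa b$, with $\kappa$ absolute, bound the right-hand side of (H3) for distinct lines. We show by induction that $d_{L_i}(x,Y_{v_{i-1}})\leq(\kappa+1)b$. This is clear for $i=1$. If it holds for $i$, then $d_{L_i}(x,L_{i+1})\geq J-O(b)>\kappa b$. Hence $d_{L_{i+1}}(x,L_i)\leq\kappa b$ by (H3), and the bound for $i+1$ follows. By symmetry $d_{L_i}(y,Y_{v_i})\leq(\kappa+1)b$.

Now (H2) provides the segments $\sigma_i$, running from near $Y_{v_{i-1}}$ to near $Y_{v_i}$. The points of $\sigma_i$ project to $L_{i+1}$ within $O(b)$ of the projection of $x$. So, after shortening them by $O(b)$, the segments are disjoint and occur in the stated order. The assertion on $\eta_i$ follows from the quasiconvexity of $Y_{v_i}$. The estimate for $d_{L_i}(L_{i-1},L_{i+1})$ holds because $L_{i-1}$ meets $Y_{v_{i-1}}$ and $L_{i+1}$ meets $Y_{v_i}$. This proves 1.

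Up to $O(b)$, the segment $\sigma_i$ is the whole part of $[x,y]$ running along $L_i$. So the $L_i$ are distinct. Any other line runs along each $\sigma_i$ and each $\eta_i$ for a length $O(b)$. It cannot cover a whole $\sigma_i$, and 2 follows.

By 1, distinct vertices have disjoint carriers. They therefore give distinct members of the wall system, whose carriers form a locally finite family. A wall $W_v$ crosses $L$ exactly when $L$ is the line of an edge at $v$, and by 2 at most one edge has line $L$. The rest of 3 is immediate from 1 and 2.\eop

Let $\eps'$ be the sum of the functions of the walls $W_v$. At each pair of points only finitely many terms are non-zero.

\begin{lemma}\label{choice} The colouring $\chi$ can be chosen so that the following hold.
\begin{enumerate}
\item A finitely generated free subgroup $H'$ of $G$ preserves $\eps'$ and acts cocompactly on $Z$.
\item If $A$ is the axis of an element $g$ with $0<\|g\|\leq r'$, then $d_A(Z)\leq20\|g\|+10J$.
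\end{enumerate}
\end{lemma}

\pf Call a path in $\TT$ \emph{periodic} if it has $16l$ edges, for some $l\geq1$, and some $g\in G$ satisfies $gL_i=L_{i+l}$ for $i\leq15l$. Whether a given path is periodic depends only on the colours of its own edges. The notion is unchanged when $\Gamma$ moves both the path and the colouring. We first construct a $\Gamma$-invariant random colouring without periodic paths.

Let $\Psi$ be the free product of groups $\langle z_L\rangle$ of order two, for all $L\in\LL$. Let $\UU$ be its tree, the edge $\{w,wz_L\}$ being labelled $L$, and put $e_L=\{1,z_L\}$. The group $\Lambda=\Psi\rtimes G$ acts on $\UU$. The stabilizers of distinct lines intersect trivially, so lemma \ref{colour} applies and gives a set $\Omega$ of colourings of $\UU$. Let $\Phi\rtimes H$ act on $\Omega\times\{\pm1\}$ by
$$h(c,\theta)=(hc,\theta),\qquad s_L(c,\theta)=(\xi^{-1}c,-\theta),\quad\mbox{where } \xi=z_L\,h_L^{\theta j(L,c(e_L))}\in\Lambda .$$
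The element $\xi$ preserves $e_L$, and $z_L$ commutes with $h_L$. Hence $s_L$ acts as an involution. Also $hs_Lh^{-1}$ acts as $s_{hL}$, so this is indeed an action. It preserves the product measure, because $s_L$ is given by a fixed element of $\Lambda$ on each set where $\theta$ and $c(e_L)$ are constant.

For $c\in\Omega$ and $v\in\Phi$ write $v^{-1}(c,1)=(c_v,\pm1)$, and give the edge $\{v,vs_L\}$ the colour $c_v(e_L)$. This defines a colouring $\chi_c$ of $\TT$. The map $c\mapsto\chi_c$ is $\Gamma$-equivariant, so the distribution of $\chi_c$ is $\Gamma$-invariant. By induction on the length of $v$ we have $c_v=(w_vg_v)^{-1}c$, where $w_1=1$ and $w_{vs_L}=w_vz_{g_vL}$. Thus $v\mapsto w_v$ maps each path of $\TT$ to a path of $\UU$ with the same lines and the same colours.

Suppose that $\chi_c$ has a periodic path. The word of its image in $\UU$ has period $l$. Let $l_0$ be the length of the primitive root of the first $l$ letters. By lemma \ref{shape}, the colour of an inner edge is determined by $d_{L_i}(L_{i-1},L_{i+1})$, and hence by the corresponding letter. So the colours of the $16l-2$ inner edges have period $l_0$. The path formed by these edges has a word of length $16l-4\geq12l_0$, and this contradicts lemma \ref{colour}.

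Now consider the paths of $\TT$ having at most $16r'$ edges, and in which consecutive lines are at distance at most $r'+J$. This condition does not depend on the colouring. Such paths form finitely many $\Gamma$-orbits, since $\LL$ is locally finite. By lemma \ref{periodic} there is a colouring $\chi$, whose stabilizer $\Gamma_0$ has finite index in $\Gamma$, for which none of these paths is periodic. We show that $\chi$ has the required properties.

For $\gamma=vh\in\Gamma_0$, with $v\in\Phi$ and $h\in H$, put $\phi(\gamma)=g_vh$. Since $\gamma$ preserves colours and parities, induction on the length of a vertex $v'$ gives $g_{\gamma v'}=\phi(\gamma)g_{v'}h^{-1}$. Hence $\phi$ is a homomorphism, and $\phi(\gamma)W_{v'}=W_{\gamma v'}$. It is injective, because the carriers $Y_v$ are disjoint. As $\Gamma_0$ has finite index in $\Phi\rtimes H$, the group $H'=\phi(\Gamma_0)$ satisfies 1.

Suppose that 2 fails for $g$. Then $A\notin\LL$, and some geodesic $[x,y]$ as in lemma \ref{shape} has a subsegment $\sigma$ of length at least $20\|g\|+9J$ running along $A$. If $\sigma$ contains no whole $\sigma_i$, then a part of it of length at least $20\|g\|+4J$ lies in a single $\eta_i$. This is impossible, because $W_{v_i}$ is $r'$-aperiodic.

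Hence the set $\mathcal M$ of lines $L$ with $d_A(L)\geq J/2$ is not empty. Its members project to bounded intervals of $A$, and any two of these overlap in length $O(b)$. So they are ordered along $A$ like the integers, and $g$ shifts them by some number $l$ of places, with $1\leq l\leq3\|g\|/J\leq r'$. Consecutive members are at distance at most $r'+J$. At least $16l$ consecutive intervals meet the central part of $\sigma$ of length $20\|g\|$. The corresponding lines have $d_L(x,y)\geq J/3$, so they are among the $L_i$. Conversely, an $L_i$ lying between two of them has $\sigma_i\subseteq\sigma$, and so belongs to $\mathcal M$. We have found a periodic path of the excluded kind, a contradiction.\eop

We carry out this construction for one wall in each orbit. The triples $(H',Z,\eps')$ and their translates will be called \emph{extended walls}. The added pieces might cancel the separation achieved by the original walls. The next lemma shows that enough separation remains.

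\begin{lemma}\label{separate} Consider pairs $x,y\in X$ with $d_L(x,y)\leq n\beta$ for every line $L$. The number of extended walls separating such a pair tends to infinity with $d(x,y)$.
\end{lemma}

\pf The original system is proper, and boundedly many carriers meet a ball of radius $10J$. So there is $s$ such that any two points at distance at least $s$ are separated by a wall whose carrier is more than $10J$ away from both. Applying this to two points of a geodesic in a line, we see that every line is crossed by some wall.

Let $\gamma=[x,y]$, and let $[x',y']$ be a subsegment of length $s$. It suffices to find an extended wall which separates $x$ and $y$, and whose carrier meets $\gamma$ only within $2n\beta$ of $[x',y']$. Indeed, subsegments far apart then give different extended walls. There are two cases.

{\bf Case 1.} $d_L(x',y')<J/2$ for every line $L$.

Take a wall separating $x'$ and $y'$, with carrier more than $10J$ away from both. It occurs as a piece $W_v$ of an extended wall. Its carrier $Y_v$ contains a point $z$ of $[x',y']$, and by quasiconvexity it misses the rest of $\gamma$. Suppose that another piece meets $\gamma$, at $z'$, and decompose $[z,z']\subseteq\gamma$ as in lemma \ref{shape}. The segment $\eta_0\sigma_1$ stays within $3J$ of $Y_v$, so it lies in $[x',y']$. Then $d_{L_1}(x',y')\geq J-O(b)$, a contradiction. So only $W_v$ contributes to $\eps'(x,y)$, and $\eps'(x,y)=1$.

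{\bf Case 2.} $d_L(x',y')\geq J/2$ for some line $L$.

After translating and possibly reversing the coordinate $t_L$, we have $t_L(x)=0$ and $t_L(y)\geq J/2-O(\delta)$. Take a wall crossing $L$, and move it by a power of $h_L$ so that $t_L=J/4+O(b)$ on its carrier. It separates $x$ and $y$. The tree $\TT$ has vertices of both parities. So this wall occurs as a piece $W_v$ of an extended wall in which its partner along $L$ lies on the negative side.

Take $z\in Y_v\cap\gamma$. Suppose that another piece meets $\gamma$ at $z'$, and decompose $[z,z']$ as before. The segment $\sigma_1$ starts at a point of $\gamma$ where $t_L=J/4+O(b)$. It therefore runs along $L$ for a length at least $J/5$, which forces $L_1=L$. By the choice of the partner, $t_L(z')\leq J/4-J+O(b)$. This is impossible for a point of $\gamma$. So again $\eps'(x,y)=1$. The carrier meets $\gamma$ only in the part running along $L$, which is within $2n\beta$ of $[x',y']$.\eop

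We can now pass to the quotient.

\begin{lemma}\label{descend} Each extended wall $(H',Z,\eps')$ gives a wall $(\ov H,\ov Y,\ov\eps)$ of $(\ov G,\ov X)$, where $\ov H$ is the image of $H'$ and $\ov Y$ is the closed $6\rho$-neighbourhood of $\zeta Z$. These walls form a proper system.
\end{lemma}

\pf Since $d_L(Z)\leq3J$ for every line, (c) gives $H'\cap N=1$. So $\ov H$ is free, and it acts cocompactly on $\ov Y$. Geodesics with ends in $Z$ are thin and stay within $3J$ of $Z$. By lemma \ref{metric} the set $\zeta Z$ is $(M+1)$-quasiconvex, and therefore $\ov Y$ is $a$-quasiconvex.

For $x,y\in X$ put
$$E(x,y)=\sum_{u\in N}\eps'(ux,uy).$$
The sum is finite, because only finitely many $u^{-1}Z$ meet $[x,y]$. The function $E$ is additive and invariant under $NH'$. It follows that $u\mapsto E(x,ux)$ is a homomorphism $N\to\mathbb F_2$, independent of $x$. To evaluate it at $h_L^n$, take $x\in L$ and group the terms by cosets $u\langle h_L^n\rangle$. The terms of one coset telescope to the number, modulo $2$, of the $W_v$ crossing $uL$. This is zero by lemma \ref{shape}. Since the $h_L^n$ generate $N$, the homomorphism is trivial. Thus $E$ descends to a function $\ov\eps$ on $\zeta X\times\zeta X$.

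The group $\ov H$ is torsion-free, so it acts freely on $\ov X$. We may therefore choose an $\ov H$-equivariant map of sets $f:\ov X\to\zeta X$ which is the identity on $\zeta X$ and moves points by at most $\rho$. Put $\ov\eps(\ov x,\ov y)=\ov\eps(f\ov x,f\ov y)$. Suppose that $\ov x\notin\ov Y$ and $d(\ov x,\ov y)\leq1$. By part 2 of lemma \ref{metric}, suitable lifts of $f\ov x$ and $f\ov y$ are joined by a path avoiding $NZ$. Hence $\ov\eps(\ov x,\ov y)=0$, and we have a wall.

It is enough to check properness on $\zeta X$. Given two points of $\zeta X$, choose lifts $x,y$ at minimal distance. Then
$$d_L(x,y)\leq\tfrac12n\|h_L\|+O(\delta)$$
for every line $L$, since otherwise $h_L^{\pm n}y$ would be closer to $x$. So lemma \ref{separate} applies to $x$ and $y$. Let $Z$ be the carrier of an extended wall separating them, and take $z\in Z\cap[x,y]$. If $uz'\in[x,y]$, with $u\in N$ and $z'\in Z$, then
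$$d_L(z',uz')\leq d_L(z',z)+d_L(z,uz')\leq3J+\tfrac12n\|h_L\|+O(\delta)$$
for every $L$. Hence $u=1$, by (c). Consequently the image of this extended wall separates $\zeta x$ and $\zeta y$, and different extended walls separating $x$ and $y$ have different images. The new system is therefore proper.\eop

Extending the walls increased the additive constant in the definition of aperiodicity from $a$ to $10J$. The rescaling brings it back.

\begin{lemma}\label{aperiodic} If $r'$ is large enough, the walls of lemma \ref{descend} are $r$-aperiodic.
\end{lemma}

\pf Suppose that $\ov g\in\ov G$ has axis $\ov A$, with $0<\|\ov g\|\leq r$ and $d_{\ov A}(\ov Y)>20\|\ov g\|+a$. If $\|\ov g\|<1$, replace $\ov g$ by a power whose length lies in $[1,2]$. In either case
$$d_{\ov A}(\zeta Z)\geq20\|\ov g\|+a-O(\rho).$$
Apply (H2) and part 3 of lemma \ref{metric}. We find a geodesic $\alpha$ with ends in $Z$, and points $\ov x,\ov y\in\ov A$ at distance $a/2$, with the following property. For $0\leq i\leq20$ there are $x_i,y_i\in\alpha$ whose images lie within $\rho/2$ of $\ov g^i\ov x$ and $\ov g^i\ov y$, respectively. Since $\zeta\alpha$ is a quasi-geodesic, we can orient $\alpha$ so that each $x_i$ precedes $y_i$. Since $\zeta$ is $\lambda$-Lipschitz, $d(x_0,y_0)\geq a/(3\lambda)$.

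By part 1 of lemma \ref{metric}, for each $i<20$ some preimage of $\ov g$ in $G$ moves $x_i$ to within $R$ of $x_{i+1}$. The same holds for $y_i$ and $y_{i+1}$. All these preimages are equal. Indeed, let $g,g'$ be two preimages, and let $z,z'\in\alpha$ be such that $gz$ and $g'z'$ lie within $R$ of $\alpha$. Then $gz$ is joined to $g'z$ by two segments of length at most $R$, a piece of $\alpha$ and a piece of $g'\alpha$. So $d_L(gz,g'z)\leq2R+2/\lambda+O(\delta)<9R$ for every line $L$, and (c) gives $g'g^{-1}=1$.

Call this preimage $g$, and let $A$ be its axis. We have
$$1/\lambda\leq\|g\|\leq d(x_0,x_1)+R.$$
As $\zeta\alpha$ is an $(M,M)$-quasi-geodesic, the right-hand side is bounded in terms of $r$ and our fixed constants. We take $r'$ larger than this bound.

The element $g^{20}$ moves $x_0$ and $y_0$ to within $20R$ of $x_{20}$ and $y_{20}$. So, up to $O(R)$, it acts on $[x_0,y_0]$ as a translation along $\alpha$. By (H4), the distance from $A$ is constant on $[x_0,y_0]$ up to $O(R)$. Up to $O(\delta)$, the distance from $A$ along a geodesic first decreases at unit speed, then may stay at zero, and then increases at unit speed. Since $d(x_0,y_0)$ is a large multiple of $R$, the points $x_0,y_0$ lie within $O(R)$ of $A$. Hence so do $x_{20},y_{20}$, and the length of the translation is $20\|g\|+O(R)$. These four points span a subsegment of $\alpha$ of length at least $20\|g\|+d(x_0,y_0)-O(R)$. By the choice of $a$,
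$$d_A(Z)\geq20\|g\|+\frac{a}{3\lambda}-O(R)>20\|g\|+\frac1\lambda\geq20\|g\|+10J.$$
This contradicts lemma \ref{choice}.\eop

The proof of proposition \ref{walls} is complete, and the first theorem follows.

\bigskip

{\bf Theorem A} \emph{There is an integer $n_0$ such that, for every $m\geq 2$ and every odd $n\geq n_0$, the group $B(m,n)$ is the direct limit of a sequence of epimorphisms $G_0\to G_1\to\cdots$ with the following properties. Each $G_i$ is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex, and its finite subgroups have order dividing $n$.}

\bigskip

\pf Take the sequence of theorem \ref{DG}, a proper wall system on $X_i$, and a point $o\in X_i$. A wall $(H,Y,\eps)$ divides $G_i$ into two parts, according to the value of $\eps(o,go)$. The subgroup $H$ is quasiconvex and preserves this partition. It has finitely many orbits on the edges of the Cayley graph joining the two parts.

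We discard the trivial partitions. Each of the others arises from boundedly many walls, since finitely many walls separate two given points and there are finitely many orbits. By Sageev's theorem \cite{sageev} (see also \cite{hw}), a hyperbolic group acts cocompactly on the CAT(0) cube complex dual to finitely many orbits of such partitions. The distance between the vertices corresponding to $1$ and $g$ is the number of partitions separating them, and this tends to infinity with $g$. So the action is proper.\eop

We now look for quotients of the groups $G_i$ whose group algebras have rings of fractions. The following is a form of Schreve's factorization property \cite{schreve}.

\begin{lemma}\label{raag} Every homomorphism from a finitely generated right-angled Artin group $A$ to a finite group $Q$ factors through a torsion-free virtually abelian quotient of $A$.
\end{lemma}

\pf We use induction on the number of standard generators. Write $A=\langle A_1,t\mid[t,A_2]=1\rangle$, where $A_1$ is generated by the generators other than $t$, and $A_2\leq A_1$. Let $Q_1,Q_2$ be the images of $A_1,A_2$ in $Q$. By induction $A_1\to Q_1$ factors through a torsion-free virtually abelian group $T$. The group $A$ maps to $T$ by killing $t$.

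The map $A\to Q$ factors through $V=\langle Q_1,t\mid[t,Q_2]=1\rangle$. The kernel $F$ of the retraction $V\to Q_1$ that kills $t$ is free of finite rank. Put $F_0=F\cap\ker(V\to Q)$. The group $F/F_0'$ is torsion-free, because an element $f\in F\setminus F_0$ has non-trivial image in the abelianization of the free group $\langle F_0,f\rangle$.

Consider the image of $A$ in the virtually abelian group $V/F_0'\times T$. The map to $Q$ factors through it. An element of finite order in this image is trivial in $T$, hence in $Q_1$. So it lies in $F/F_0'$, and is trivial.\eop

\begin{prop}\label{quotient} Let $G$ be one of the groups $G_i$, and $\Delta$ a finite set of non-trivial elements of $G$. Then $G$ has a virtually abelian quotient $E$ such that
\begin{enumerate}
\item the elements of $\Delta$ have non-trivial images in $E$;
\item the finite subgroups of $E$ have order dividing $n$;
\item $E$ has no non-trivial finite normal subgroup.
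\end{enumerate}
\end{prop}

\pf The group $G$ has no non-trivial finite normal subgroup, since its virtually cyclic subgroups are cyclic. Being non-elementary hyperbolic, it therefore has infinite non-trivial conjugacy classes. Choose $n+1$ distinct conjugates of each element of $\Delta$.

By Theorem A and Agol's theorem \cite{agol}, $G$ is virtually compact special. So $G$ is residually finite, and some subgroup of finite index is a retract of a subgroup of finite index in a finitely generated right-angled Artin group $A$ \cite{haglund}. Moreover $G$ is good in the sense of Serre \cite{mz}. We can therefore choose a torsion-free normal subgroup $M_0$ of finite index in $G$ with two properties. The chosen conjugates remain distinct in $G/M_0$, and $M_0$ is a subgroup of $A$ on which $A$ induces the full profinite topology. Let $M_0\geq M_1\geq\cdots$ be a cofinal chain of normal subgroups of finite index in $G$. Goodness gives $\varinjlim_jH^k(M_j,\mathbb F_q)=0$ for all $k>0$ and all primes $q$.

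We claim that, for some $j$, every subgroup of $G/M_j$ meeting $M_0/M_j$ trivially has order dividing $n$. Otherwise each $G/M_j$ has such a subgroup $P_j$ whose order is a prime power not dividing $n$. By K\"onig's lemma we may assume that $P_{j+1}$ maps isomorphically onto $P_j$, so that all of them are $q$-groups for one prime $q$. Let $C$ be the cube complex of Theorem A. Then $P_0$ acts on the compact space $\varprojlim C/M_j$, which has the mod $q$ \v Cech cohomology of a point. By Smith's theorem (\cite{bredon}, III.7) there is a fixed point. Hence $P_0$ fixes a point of $C/M_0$, and so it is the image of a finite subgroup of $G$. This contradiction proves the claim.

By lemma \ref{raag}, $M_j$ contains a normal subgroup of $M_0$ with torsion-free virtually abelian quotient. Let $U$ be the intersection of its finitely many $G$-conjugates. Then $M_0/U$ is torsion-free and $G/U$ is virtually abelian. A finite subgroup of $G/U$ embeds in $G/M_0$, so by the claim its order divides $n$.

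Let $E$ be the quotient of $G/U$ by its largest finite normal subgroup. Then 2 and 3 hold. That normal subgroup has order at most $n$, while each element of $\Delta$ has more than $n$ conjugates in $G/U$. This gives 1.\eop

We shall use Moody's solution of the Goldie rank conjecture \cite{moody} (see also \cite{klm}). It states that, if $E$ is polycyclic-by-finite and has no non-trivial finite normal subgroup, then for every field $K$ the classical ring of fractions of $K[E]$ is $M_l(D)$. Here $D$ is a division ring, and $l$ is the least common multiple of the orders of the finite subgroups of $E$.

\bigskip

{\bf Theorem B} \emph{Let $K$ be any field, let $m\geq 2$, and let $n\geq n_0$ be odd. There is a division $K$-algebra $D$ such that the group algebra $K[B(m,n)]$ embeds in the matrix ring $M_n(D)$.}

\bigskip

\pf Apply proposition \ref{quotient} to $G_i$ and its non-trivial elements of length at most $i$ in the generators of $G_0$. Call the resulting quotient $E_i$. An element of the free group $G_0$ which is trivial in $B(m,n)$ is trivial in $E_i$ for all large $i$. Any other element is non-trivial in $E_i$ for all large $i$. So, for a non-principal ultrafilter $\omega$, the natural map from $K[G_0]$ to the ultraproduct $\prod_\omega K[E_i]$ induces an embedding of $K[B(m,n)]$.

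By Moody's theorem $K[E_i]\subseteq M_{l_i}(D_i)$, where $D_i$ is a division $K$-algebra and $l_i$ divides $n$. Repeating blocks along the diagonal embeds $K[E_i]$ in $M_n(D_i)$. The ultraproduct $D=\prod_\omega D_i$ is a division $K$-algebra, and $\prod_\omega M_n(D_i)=M_n(D)$.\eop

For completeness we include a proof of the known case of characteristic two (see \cite{dw}).

\begin{lemma}\label{two} If $D$ has characteristic $2$, every unipotent subgroup $H$ of $\gl nD$ is conjugate to a unitriangular group.
\end{lemma}

\pf Put $V=D^n$ and use induction on $n$. We may assume that $H\neq1$. Call a subgroup of $H$ \emph{triangular} if it is conjugate to a unitriangular group. By induction, every subgroup with a proper non-zero invariant subspace is triangular. Every triangular subgroup lies in a maximal one, because fixed spaces stabilize along a chain of subgroups.

Suppose that two distinct maximal triangular subgroups $P,Q$ intersect non-trivially, and choose them with $U=C_V(P\cap Q)$ of least dimension. The stabilizer of $U$ lies in a maximal triangular subgroup $T$. Put $P_0=C_P(U)$, so that $C_V(P_0)=U$. If $P_0=P$, then $P=T$. Otherwise $N_P(P_0)>P_0$, because $P$ is nilpotent. This normalizer lies in $P\cap T$ and has a fixed space smaller than $U$, so again $P=T$. In the same way $Q=T$, a contradiction.

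Now $H$ is a $2$-group. Any two involutions generate a finite $2$-group, which fixes a non-zero vector. So all the involutions lie in a single maximal triangular subgroup $P$. This subgroup is normal, and $C_V(P)$ is a proper non-zero $H$-invariant subspace.\eop

Kolchin's problem can now be settled.

\bigskip

{\bf Theorem C} \emph{Let $p$ be an odd prime and $n\geq n_0$ a power of $p$. There is a division ring $D$ of characteristic $p$ such that $\gl nD$ contains a two-generator unipotent subgroup which is not nilpotent, namely a copy of $B(2,n)$. Kolchin's theorem holds for all division rings of a given characteristic if and only if that characteristic is $0$ or $2$.}

\bigskip

\pf Theorem B, with $K=\mathbb F_p$, embeds $H=B(2,n)$ in $\gl nD$. Since $n$ is a power of $p$, every $h\in H$ satisfies $(h-1)^n=h^n-1=0$. The group $H$ is infinite, finitely generated and periodic, so it is not nilpotent. The last assertion follows from this, lemma \ref{two} and Mochizuki's theorem in characteristic zero \cite{mochizuki}.\eop

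\end{document}
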